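# Strong convergence of gradients for nonconvex Hamilton–Jacobi equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the gradients of vanishing viscosity approximations converge strongly for Hamilton–Jacobi equations in several variables, with a nondegeneracy condition in place of convexity. The convergence holds at every point where the limit is differentiable. In any dimension, it suffices that no line has contact of order greater than three with the zero set of the equation in the gradient variable. In two space dimensions the result covers generic Hamiltonians $H(p)$. We also obtain continuity of the gradient wherever it exists, and compactness of bounded sets of solutions in $W^{1,1}_{\rm loc}$. An example shows that Tartar's one-dimensional condition does not give such compactness in the plane.

**Keywords:** Hamilton–Jacobi equations, nonconvex Hamiltonians, vanishing viscosity, compactness.

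**Mathematics Subject Classification:** 35F21, 35D40, 35B65.

## 1. Introduction

The viscosity solutions of Crandall and Lions [9] arise as uniform limits of solutions $u^\epsilon$ of regularized equations such as
$$u^\epsilon+H(x,Du^\epsilon)=\epsilon\Delta u^\epsilon\qquad\text{or}\qquad u^\epsilon_t+H(x,Du^\epsilon)=\epsilon\Delta u^\epsilon .$$
The general theory gives only weak convergence of $Du^\epsilon$. More is known in two classical situations. If $H$ is uniformly convex, semiconcavity gives almost everywhere convergence of the gradients, continuity of $Du$ where it exists, and compactness in $W^{1,1}_{\rm loc}$ (see [13], [7], [1]). In one space dimension, $u_x$ solves a scalar conservation law and the theories of Kruzhkov [12] and Tartar [17] apply. In particular, compactness holds if $H=H(p)$ is affine on no interval.

Neither approach is available for nonconvex $H$ in several dimensions. Evans [10] introduced the nonlinear adjoint method, with a compensated compactness technique, to study this case. Tran [18] developed the method for static equations and proposed to combine it with compensated compactness. Further developments are in [5], [6]. For nonconvex $H$, the basic estimates on $D^2u^\epsilon$ are weighted by the adjoint density, which may concentrate on null sets. To our knowledge, no analogue of Tartar's theorem has been proved for such Hamiltonians in more than one space dimension.

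We prove such a theorem, in a pointwise form. For the stationary problem it says the following. Let the $u^\epsilon$ be equi-Lipschitz and converge to $u$. If $u$ is differentiable at $x_0$, and at $(x_0,Du(x_0))$ there is no $e\neq0$ with
$$D_pH\cdot e=D_p^2H[e,e]=D^3_pH[e,e,e]=0,$$
then $Du^\epsilon(x)\to Du(x_0)$ as $(x,\epsilon)\to(x_0,0)$. For time-dependent problems the first derivative is dropped from this condition. With two space variables, a weaker condition suffices, and it holds everywhere for generic $H(p)$. With three or more space variables, our condition is open but not generic, and the generic case is not settled here.

The proof uses neither entropies nor the adjoint equation. We show that a persistent oscillation must spread over a large, nearly flat piece of a plane in space-time. This forces the graph of $H$ to have high contact with a line. Some ingredients are familiar: two-point moduli of continuity (see [2]), iteration over scales as in [3], and the comparison of two opposite rays from the splitting theorem of Cheeger and Gromoll [8]. For scalar conservation laws, related pointwise results were proved by Silvestre [16] using the kinetic formulation.

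**Outline of this paper.** Section 2 treats the model equation
$$w_t+H(Dw)=0 .$$
We show that oscillations which exceed a given slope by $a$ are damped within a time polynomial in $1/a$. This is the main step. Section 3 iterates this estimate to prove the main result, Theorem 3.2, for general static and time-dependent equations. Section 4 gives consequences, including the double-well Hamiltonian in every dimension, and two counterexamples. Genericity is proved in the Appendix.

## 2. Cauchy problem in $\mathbb R^n$ – The decay of oscillations

Consider
$$w_t+H(Dw)=0\qquad\text{in }\mathbb R^n\times(0,\infty).\tag{2.1}$$
In this section points are written $X=(x,y,t)\in\mathbb R\times\mathbb R^{n-1}\times\mathbb R$, momenta are written $p=(c,q)\in\mathbb R\times\mathbb R^{n-1}$, and $e_1=(1,0,0)$. Fix $C_0\ge1$, $k\ge3$ and $0<c_*\le\eta\le1$. We assume that $H$ is smooth and satisfies:

**(H1)** $|H(0)|,|DH(0)|\le C_0$, $\ |D^jH|\le C_0$ for $2\le j\le k+1$, and $D_q^2H\ge C_0^{-1}I$.

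**(H2)** At each $p$ with $c_*\le|p|\le3\eta$, one of the following holds:

- (a) $|D^2H(p)[e^2]|+|D^3H(p)[e^3]|\ge C_0^{-1}$ for all unit vectors $e$;
- (b) $n=2$, $|\det D^2H(p)|\ge C_0^{-1}$, and $\sum_{j=2}^k|D^jH(p)[e^j]|\ge C_0^{-1}$ for all unit vectors $e$.

In Section 3, the convexity in $q$ will follow from nondegeneracy by a choice of coordinates.

**Theorem 2.1.** *There are $K\ge1$ and $a_0>0$, depending only on $n,k,C_0,\eta$, with the following property. Let $0<a\le a_0$ and $c_0\ge c_*$, and let $w$ be a Lipschitz viscosity solution of (2.1) with $|Dw|\le\eta$. If*
$$w(X+\lambda e_1)-w(X)\le1+c_0\lambda\qquad(\lambda\ge0,\ t=0),$$
*then*
$$w(X+\lambda e_1)-w(X)\le a+(c_0+a)\lambda\qquad(\lambda\ge0,\ t\ge a^{-K}).$$

**Conventions.** The letter $C$ denotes constants depending only on $n,k,C_0,\eta$. In this section, $O(B)$ denotes a quantity of absolute value at most $a^{-C}B$. We set
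$$\mu=a^2/16,\quad\rho=a^5,\quad r=a^6,\quad\delta=a^{K_1},\quad\tau=\delta^{10},\quad K=70K_1 .$$
No constant $C$ depends on $K_1$. We take $K_1$ large and then $a_0$ small. Thus each of the finitely many terms $O(\delta^\gamma)$, $\gamma>0$, that occur below is smaller than any required fixed power of $a$.

For the rest of the section we assume that the conclusion of Theorem 2.1 fails.

**Lemma 2.2.** *There are $\bar c\in[c_*,\eta]$, $\lambda_0\in[a,2/a]$, $E\in(0,2]$ and $t_1\ge2\tau^{-2}$ such that, for $t\in I:=(t_1-2\tau^{-2},\infty)$,*
$$w(X+\lambda e_1)-w(X)\le E+\bar c\lambda-\mu(\lambda-\lambda_0)^2\qquad(0\le\lambda\le2\lambda_0).$$
*For $\lambda=\lambda_0$ and some $X$ with $t=t_1$, the two sides differ by at most $\tau^4$.*

**Proof.** By comparison, $\omega(\lambda,t)=\sup_{x,y}[w(X+\lambda e_1)-w(X)]$ is nonincreasing in $t$. Put
$$\psi(\lambda)=(c_0+a)\lambda-\mu\lambda^2,\qquad\phi(t)=\max_{0\le\lambda\le4/a}[\omega(\lambda,t)-\psi(\lambda)].$$
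On $[0,4/a]$ we have $\psi(\lambda)\ge(c_0+3a/4)\lambda$ and $\psi'\ge c_0$. Since $\omega\le1+c_0\lambda$, the conclusion of the theorem can fail only at some $\lambda<1/a$. Hence $a<\phi\le1$ on $[0,a^{-K}]=[0,\tau^{-7}]$.

As $\phi$ is nonincreasing, there is $t_1\le\tau^{-7}$ with $\phi(t_1-2\tau^{-2})-\phi(t_1)<\tau^4$. Let $\lambda_0$ be a maximizer in $\phi(t_1)$. Then $a<1-3a\lambda_0/4$ and $a+\psi(\lambda_0)<\eta\lambda_0$, so $a\le\lambda_0\le2/a$. Take $\bar c=\psi'(\lambda_0)\le\psi(\lambda_0)/\lambda_0\le\eta$ and $E=\phi(t_1-2\tau^{-2})+\mu\lambda_0^2$. Expanding $\psi$ at $\lambda_0$ gives both assertions. ∎

Replace $w$ by $w-\bar cx$ and translate $H$ accordingly. Then
$$w(X+\lambda e_1)-w(X)\le E-\mu(\lambda-\lambda_0)^2\qquad(0\le\lambda\le2\lambda_0,\ t\in I).\tag{2.2}$$
Define the *deficit*
$$d(X)=E-\max_{0\le\lambda\le2\lambda_0}[w(X+\lambda e_1)-w(X)],\qquad\Gamma=\{X:t\in I,\ d(X)<\rho\}.$$
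The function $d$ is $C$-Lipschitz, and $d\ge0$ for $t\in I$. For $|\sigma|\le\rho$, put $w_\sigma=w-\sigma x$ and
$$M_\sigma(X)=\max_{0\le\lambda\le2\lambda_0}w_\sigma(X+\lambda e_1),\qquad m_\sigma(X)=\min_{|s|\le\lambda_0/2}w_\sigma(X+se_1).$$
These are the values of $w_\sigma$ at the crest and at the trough of the oscillation located at $X$.

**Lemma 2.3.** *On $\Gamma$,*
$$M_\sigma=w_\sigma+E-\sigma\lambda_0+O(d+\sigma^2),\qquad m_\sigma=w_\sigma+O(d+\sigma^2),\tag{2.3}$$
*and every minimizer in $m_\sigma$ satisfies $s=O(\sqrt d+|\sigma|)$. Both functions are locally independent of $x$ on $\Gamma$. As functions of $(y,t)$, $M_\sigma$ is a subsolution and $m_\sigma$ is a supersolution of*
$$U_t+H(\sigma,D_yU)=0.\tag{2.4}$$

**Proof.** Let $\lambda^*$ be a maximizer in $d(X)$. By (2.2), $\mu(\lambda^*-\lambda_0)^2\le d$. Also
$$w_\sigma(X+\lambda e_1)-w_\sigma(X)-E+\sigma\lambda_0\le-\sigma(\lambda-\lambda_0)-\mu(\lambda-\lambda_0)^2,$$
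and at $\lambda=\lambda^*$ the left side is at least $-d-|\sigma|\sqrt{d/\mu}$. Next, (2.2) applied to the points $X+se_1$ and $X+\lambda^*e_1$ gives
$$w_\sigma(X+se_1)-w_\sigma(X)\ge-d-\sigma s+\mu(\lambda^*-\lambda_0-s)^2\ge-2d-\sigma s+\tfrac\mu2s^2 .$$
These inequalities prove (2.3). They also show that all extremizers satisfy
$$|\lambda-\lambda_0|,\ |s|\le C\big(\sqrt{d/\mu}+|\sigma|/\mu\big)\le Ca^{3/2}<\lambda_0/4 .$$
The extrema are therefore interior, and do not change when $x$ varies slightly. A test function of $(y,t)$ touching $M_\sigma$ from above touches $w_\sigma$ from above at the maximizer. This gives the subsolution property. The argument for $m_\sigma$ is the same. ∎

Let $L(\sigma,v)=\sup_q[q\cdot v-H(\sigma,q)]$. By (H1), $L$ is uniformly convex in $v$, and its derivatives of orders $2$, $3$ and $4$ are bounded by $C$.

By a *path in $\Gamma$* we mean a curve $(x(t),y(t),t)$ in $\Gamma$ that is Lipschitz except for finitely many jumps of $x$, with the jump segments also in $\Gamma$. Since (2.4) is convex, mollification shows that along such a path
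$$M_\sigma(X(t''))-M_\sigma(X(t'))\le\int_{t'}^{t''}L(\sigma,\dot y)\,dt\qquad(t'<t'').\tag{2.5}$$
If $B_r(X)\subset\Gamma$ and $0<h\le r/C$, local comparison with the Hopf–Lax solution (see [4], [9]) gives
$$m_\sigma(X)\ge m_\sigma(x,y-hv,t-h)+hL(\sigma,v)\qquad\text{for some }|v|\le C.\tag{2.6}$$

**Lemma 2.4 (Approximate characteristics).** *Let $0<\theta\le\delta$, $|\sigma|\le\theta$ and $1\le S\le\theta^{-5/4}$. Let $X_0=(x_0,y_0,t_0)$ satisfy $d(X_0)\le\theta^2$ and $t_0-S-1\in I$. Then there is a path $X(s)=(x(s),y(s),t_0-s)$, $0\le s\le S$, with $X(0)=X_0$ and $|\dot y|\le C$, such that, with $v_s=(y_0-y(s))/s$,*
$$d(X(s))=O(\theta^2),\qquad w_\sigma(X(s))=w_\sigma(X_0)-sL(\sigma,v_s)+O(\theta^2),\tag{2.7}$$
$$s(v_s-v_S)=O(\theta\sqrt S),\qquad x(s)=x_0+s\,\partial_\sigma L(\sigma,v_s)+O(\theta\sqrt S).\tag{2.8}$$

**Proof.** We first claim that $d(X)=O(\theta^2)$ at every $X\in\Gamma$ with
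$$w_\sigma(X)=m_\sigma(X),\qquad(M_\sigma-m_\sigma)(X)\ge(M_\sigma-m_\sigma)(X_0).\tag{2.9}$$
Indeed, let $\lambda$ be a maximizer in $M_\sigma(X)$. By (2.9), and (2.3) at $X_0$,
$$w(X+\lambda e_1)-w(X)\ge E+\sigma(\lambda-\lambda_0)+O(\theta^2).$$
Then (2.2) gives $\lambda-\lambda_0=O(\theta)$, and the claim follows.

Take $h=\theta^2$. Given $X_j$, move linearly to the point $Y_{j+1}$ supplied by (2.6), and then jump to a point $X_{j+1}$ at which the minimum $m_\sigma(Y_{j+1})$ is attained. If $d(X_j)=O(\theta^2)$, then $d=O(\theta^2)$ on the linear piece and the jump has length $O(\theta)$. Both pieces thus lie in $\Gamma$, and the jump changes neither $M_\sigma$ nor $m_\sigma$.

By (2.5) and (2.6), $M_\sigma-m_\sigma$ does not decrease from $X_j$ to $X_{j+1}$. So $X_{j+1}$ satisfies (2.9), and $d(X_{j+1})=O(\theta^2)$ with a bound independent of $j$. Summing (2.6) and using (2.3), we get
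$$\int_0^sL(\sigma,-\dot y)\le w_\sigma(X_0)-w_\sigma(X(s))+O(\theta^2).\tag{2.10}$$

Let $b(s)=\max_{s'\le s}|y(s')-y_0+s'v_s|$. This function is continuous and $b(0+)=0$. If $b(s)\le r$, the path $s'\mapsto(x(s'),y_0-s'v_s,t_0-s')$ lies in $\Gamma$ and joins $X_0$ to $X(s)$. By (2.5) and (2.3),
$$w_{\sigma'}(X_0)-w_{\sigma'}(X(s))\le sL(\sigma',v_s)+O(\theta^2)\qquad(|\sigma'|\le2\theta).\tag{2.11}$$
Take $\sigma'=\sigma$. With (2.10) and uniform convexity, this gives the second part of (2.7) and $\int_0^s|\dot y+v_s|^2=O(\theta^2)$. Hence $b(s)=O(\theta\sqrt S)=O(\theta^{3/8})$, which is less than $r$. By continuity, these conclusions hold for all $s\le S$. The bound on $b(S)$ is the first part of (2.8).

Finally, (2.11) and (2.7) give
$$(\sigma'-\sigma)\big[x(s)-x_0-s\,\partial_\sigma L(\sigma,v_s)\big]\le CS(\sigma'-\sigma)^2+O(\theta^2).$$
The choices $\sigma'=\sigma\pm\theta/\sqrt S$ prove the second part of (2.8). ∎

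**Normalization.** Apply Lemma 2.4 at the point given by Lemma 2.2, with $\sigma=0$, $\theta=\tau^2$ and $S=\tau^{-2}$. Put $\bar q=D_vL(0,v_S)$. Up to $O(\tau)$, the path is a straight line with velocity
$$(-\partial_\sigma L(0,v_S),v_S)=DH(0,\bar q),$$
and along it $w$ is affine in $t$ with slope $L(0,v_S)$.

Move the origin to the midpoint of this line, pass to the frame moving with it, and subtract from $w$ the function $\text{const}+\bar q\cdot y+tL(0,v_S)$. The new Hamiltonian vanishes at $0$ together with its gradient. A further substitution $(x,y)\mapsto(x+\beta\cdot y,Ay)$, with $|\beta|,|A|,|A^{-1}|\le C$, makes $D_q\partial_cH(0)=0$ and $D_q^2H(0)=I$.

These operations preserve (2.2) and $d$. They preserve (H1) and the Lipschitz bound up to constants, so Lemmas 2.3 and 2.4 remain valid. We now have
$$d(0,0,t)=O(\tau),\qquad w(0,0,t)=O(\tau)\qquad(|t|\le1/\tau).\tag{2.12}$$
For some $\kappa\in\mathbb R$ and some cubic form $H_3$,
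$$\begin{aligned}H(c,q)&=\tfrac12(-\kappa c^2+|q|^2)+H_3(c,q)+\cdots,\\ L(\sigma,v)&=\tfrac12(\kappa\sigma^2+|v|^2)-H_3(\sigma,v)+\cdots,\end{aligned}\tag{2.13}$$
with remainders bounded by $C|(c,q)|^4$ and $C|(\sigma,v)|^4$.

The box $\mathcal B=\{|x|\le r,\ |y|\le r,\ |t|\le1/\tau\}$ lies in $\Gamma$. In it, define
$$f_\sigma(y,t)=M_\sigma(0,y,t)-E+\sigma\lambda_0 .$$
This function is convex in $\sigma$. By Lemma 2.3 and (2.12),
$$f_\sigma(y,t)=w_\sigma(X)+O(d(X)+\sigma^2)\quad(X\in\mathcal B),\qquad f_\sigma(0,t)=O(\tau+\sigma^2).\tag{2.14}$$
By (2.5),
$$f_\sigma(y,t)-f_\sigma(y',t')\le(t-t')\,L\Big(\sigma,\frac{y-y'}{t-t'}\Big)\qquad(t'<t).\tag{2.15}$$

**Lemma 2.5.** *We have $f_0=O(\tau)$ for $|t|\le1/(2\tau)$. The normalized Hamiltonian satisfies (a) or (b) at $p=0$, with $C$ in place of $C_0$. Moreover $\kappa=\nu^2$ with $a^3\le\nu\le C$.*

**Proof.** For the first assertion, use (2.15) to compare $(y,t)$ with $(0,\pm1/\tau)$, noting that $L(0,v)\le C|v|^2$.

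Before the normalization, $M_0$ was $\eta$-Lipschitz in $y$. We have just shown that, at a fixed time, it equals $\text{const}+\bar q\cdot y+O(\tau)$ on a ball of radius $r/C$. Hence $|\bar q|\le2\eta$ and $c_*\le|(\bar c,\bar q)|\le3\eta$. So (H2) applies at the momentum that has become the origin. In both cases (a) and (b), it gives $|\kappa|+|H_3(1,0)|\ge1/C$.

Now (2.15) with $y=y'=0$ and $t-t'=1/\tau$ gives $L(\pm\rho,0)\ge O(\tau)$. By (2.13),
$$\kappa/2\ge\rho|H_3(1,0)|-C\rho^2.$$
The two bounds together imply $\kappa\ge\rho/C\ge a^6$. ∎

The oscillation therefore sits at a saddle point of $H$. We next show that characteristics with slope $\sigma\ne0$ leave the $t$-axis with speed close to $\nu|\sigma|$. Put $R=\nu r^2$.

**Lemma 2.6.** *Let $\sigma\in\{\delta,-\delta^2\}$, $\theta=|\sigma|$, $S=\theta^{-5/4}$ and $|t_0|\le\delta^{-3}$. On the path of Lemma 2.4 starting at $(0,0,t_0)$, there is $s<S$ with*
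$$|y(s)|=R,\qquad s=\frac R{\nu\theta}+O(\theta^{-1/2}),\qquad f_\sigma(y(s),t_0-s)\le-\nu\theta R+O(\theta^2).$$

**Proof.** Let $s$ be the first time at which $|y(s)|=R$ or $s=2R/(\nu\theta)$, and write $y=y(s)$. By (2.8),
$$|x(s)|\le C(s\theta+|y|)+O(\theta^{3/8})<r.$$
Thus $X(s)\in\mathcal B$, and (2.7) and (2.14) give
$$f_\sigma(y,t_0-s)=-sL(\sigma,v_s)+O(\theta^2).\tag{2.16}$$
On the other hand, join $(y,t_0-s)$ to the $t$-axis by a segment traversed forward in time with speed $\nu\theta$. By (2.13)–(2.15), $f_\sigma(y,t_0-s)\ge-\nu\theta|y|+O(\theta^2)$. Therefore
$$sL(\sigma,v_s)\le\nu\theta|y|+O(\theta^2),\qquad|y|=s|v_s|.\tag{2.17}$$

Since $L(\sigma,v)\ge|v|^2/C-C\sigma^2$, we get $|y|^2/s=O(\theta)$. Under either stopping condition, it follows that $1/s=O(\theta)$ and $v_s=O(\theta)$. Inserting (2.13) into (2.17) gives $s(|v_s|-\nu\theta)^2=O(\theta^2)$, and so
$$|y|=\nu\theta s+O(\theta^{1/2}).$$
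This rules out $s=2R/(\nu\theta)$ and proves the first two assertions. The third follows from (2.16), (2.13) and $\frac12(\nu^2\theta^2+|v_s|^2)\ge\nu\theta|v_s|$. ∎

If $n=1$, there is no variable $y$, and Lemma 2.6 is already a contradiction. For $n\ge2$, we show that all the paths with $\sigma=\delta$ leave in nearly the same direction, and so sweep out a plane.

**Lemma 2.7.** *Let $\Lambda=\delta^{-1/8}$. There is a unit vector $\xi\in\mathbb R^{n-1}$ such that $d=O(\delta^{1/8})$ and $w=O(\delta^{1/8})$ on*
$$\Pi=\{(\nu\ell,\ell\xi,t):0\le\ell\le\Lambda,\ 0\le t\le\Lambda\}.$$

**Proof.** Apply Lemma 2.6 with $\sigma=-\delta^2$ and $t_0=-R/(\nu\delta^2)$. It gives a unit vector $\xi$ and a time $t'=-2R/(\nu\delta^2)+O(\delta^{-1})$ with
$$f_{-\delta^2}(-R\xi,t')\le-\nu\delta^2R+O(\delta^4).\tag{2.18}$$

Now take $\sigma=\delta$ and any $|t_0|\le\delta^{-5/4}$. Lemma 2.6 gives an exit point $(R\zeta,t)$ with $|\zeta|=1$, $t=O(\delta^{-5/4})$ and $f_\delta(R\zeta,t)\le-\nu\delta R+O(\delta^2)$. By convexity in $\sigma$,
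$$\delta f_\delta+f_{-\delta^2}\ge(1+\delta)f_0=O(\tau).$$
Hence
$$f_{-\delta^2}(R\zeta,t)\ge\nu\delta^2R+O(\delta^3).\tag{2.19}$$
Insert (2.18) and (2.19) into (2.15). Since $t-t'=\frac{2R}{\nu\delta^2}(1+O(\delta^{3/4}))$, the expansion (2.13) yields
$$2\nu\delta^2R\le\nu\delta^2R\Big(1+\frac{|\zeta+\xi|^2}4\Big)+O(\delta^{11/4}).$$
Thus $|\zeta-\xi|^2=4-|\zeta+\xi|^2=O(\delta^{3/4})$.

At the exit time we therefore have $v_s=-\nu\delta\xi+O(\delta^{11/8})$. By (2.8), the same holds for $v_S$. Using (2.7), (2.8) and (2.13) for all $s\le S=\delta^{-5/4}$, we obtain
$$X(s)=(\nu^2\delta s,\ \nu\delta s\,\xi,\ t_0-s)+O(\delta^{1/8}),\qquad w(X(s))=O(\delta^{3/8}),\qquad d(X(s))=O(\delta^2).$$
Given $\ell,t\in[0,\Lambda]$, the values $s=\ell/(\nu\delta)$ and $t_0=t+s$ are admissible. The lemma follows because $w$ and $d$ are $C$-Lipschitz. ∎

**Proof of Theorem 2.1.** By Lemmas 2.7 and 2.3, $\Pi\subset\Gamma$, and for $|\sigma|\le\rho$,
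$$M_\sigma=-\sigma\nu\ell+O(1),\qquad m_\sigma=-\sigma\nu\ell+O(1)\qquad\text{on }\Pi.\tag{2.20}$$
Let $e=(1,-\nu\xi)$. Then $1\le|e|\le C$ and $D^2H(0)[e^2]=0$.

Suppose that (a) holds at $0$. Apply (2.5) to a segment in $\Pi$ of duration $\Lambda$ on which $\dot\ell=-\nu\sigma$. This gives
$$\nu^2\sigma^2\le L(\sigma,-\nu\sigma\xi)+O(\Lambda^{-1})\le\nu^2\sigma^2-\sigma^3H_3(e)+C\sigma^4+O(\Lambda^{-1}).$$
Taking $\sigma=\pm\Lambda^{-1/4}$, we find $H_3(e)=O(\Lambda^{-1/4})$. This contradicts (a).

Suppose that (b) holds at $0$. Then $\xi=\pm1$, and $\Pi$ is a graph over a square of side $\Lambda$ in the $(y,t)$-plane. On this square, $M_\sigma$ and $m_\sigma$ are a subsolution and a supersolution of (2.4). By (2.20), both equal $-\sigma\nu\xi y+O(1)$.

Touch them from above and below, respectively, by this linear function plus a paraboloid of opening $O(\Lambda^{-2})$ centered in the square. We obtain $H(\sigma e)=O(\Lambda^{-1})$ for $|\sigma|\le\rho$. The Taylor polynomial of degree $k$ of $\sigma\mapsto H(\sigma e)$ is then $O(\Lambda^{-1})$ on $|\sigma|\le\Lambda^{-1/(k+1)}$. Hence all its coefficients are $O(\Lambda^{-1/(k+1)})$. This contradicts (b). ∎

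## 3. General equations in a domain – The convergence of gradients

Let $\Omega\subset\mathbb R^N$ be open, with $N\ge2$, and let $F$ be smooth. We consider
$$F(X,u,Du)=\epsilon\Delta'u\qquad\text{in }\Omega\tag{3.1}$$
in two cases:

- the *static* case, where $\Delta'=\Delta$;
- the *time-dependent* case, where $X=(x,t)$, $F=u_t+H(x,t,u,D_xu)$ and $\Delta'=\Delta_x$.

Here $Du$ is the full gradient. Solutions are classical if $\epsilon>0$, and Lipschitz viscosity solutions if $\epsilon=0$.

If $G$ is smooth and $G(P)=0$, the *order* of $G$ at $P$ in a direction $e\ne0$ is the order of the zero of $s\mapsto G(P+se)$ at $s=0$.

**Definition 3.1.** The function $G$ is *nondegenerate* at its zero $P$ if one of the following holds.

- **(A)** The order at $P$ is at most $3$ in every direction.
- **(B)** $N=3$, $DG(P)\ne0$, and the second fundamental form of $\Sigma=\{G=0\}$ at $P$ is not zero. At every other point of $\Sigma$ near $P$, the order is finite in every direction, and it is at most $3$ if the Gauss curvature vanishes at that point.

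**Theorem 3.2.** *Let $u_j$ solve (3.1) with $\epsilon=\epsilon_j\ge0$, where $\epsilon_j\to0$. Assume that the $u_j$ are equi-Lipschitz and converge locally uniformly to $u$. Let $u$ be differentiable at $X_0$, and let $G=F(X_0,u(X_0),\cdot)$ be nondegenerate at $P_0=Du(X_0)$. Then*
$$\lim_{r\to0}\ \limsup_{j\to\infty}\ \|Du_j-P_0\|_{L^\infty(B_r(X_0))}=0 .$$

Note that $G(P_0)=0$, since $u$ is a viscosity solution. From now on, constants may depend on the data of this theorem and on the number $c_*$ fixed below, but not on $j$.

**Reduction to a graph.** If $DG(P_0)=0$, we are in the static case and (A) holds. We then regard the $u_j$ as time-independent solutions of $u_t+F=\epsilon\Delta u$, for which (A) also holds. So we may assume $DG(P_0)\ne0$.

After translating and subtracting an affine function, $X_0=0$, $u(0)=0$ and $P_0=0$. Put $n=N-1$. In suitable linear coordinates $X=(z,t)$, with dual coordinates $P=(p,p_N)$, we have near $0$
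$$G(P)=g(P)\,(p_N+H_0(p)),\qquad g>0,\quad H_0(0)=0,\quad DH_0(0)=0.$$
The order of $G$ at $(p,-H_0(p))$ in the tangent direction above $e\in\mathbb R^n$ is the least $i\ge2$ with $D^iH_0(p)[e^i]\ne0$.

**Lemma 3.3.** *The coordinates $z$ can be chosen so that $Q=D^2H_0(0)$ is definite on each hyperplane $\{p_i=0\}$.*

**Proof.** Let $n_\pm$ be the numbers of positive and negative eigenvalues of $Q$. The largest subspace on which $Q$ vanishes has dimension $n-\max(n_+,n_-)$. In case (A) this dimension is at most $1$, because a cubic form has a nontrivial zero on every plane. In case (B) it is at most $1$ because $n=2$ and $Q\ne0$.

Thus $Q$ is definite on some hyperplane. The vectors $e$ such that $Q$ is definite on $\{p\cdot e=0\}$ form a nonempty open set, and we choose a basis from this set. ∎

Replace $H_0$ by $\frac12Q[p^2]+\varphi(p/b)\big(H_0-\frac12Q[p^2]\big)$, where $\varphi$ is a cutoff and $b$ is small. This leaves $H_0$ unchanged near $0$ and makes $D^2H_0$ uniformly close to $Q$. Fix $\eta>0$ small, put $\beta=\eta/N$, and fix any $c_*\in(0,\beta/4]$. By Definition 3.1 and compactness, $H_0$ satisfies (H2) for some $k$ and $C_0$.

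If $r_0$ is small, $j$ is large and $X_1\in B_{r_0}$, the implicit function theorem gives
$$F(X_1,u_j(X_1),P)=g_1(P)\,(p_N+H_1(p)),\qquad g_1\ge1/C\qquad(|P|\le\eta).\tag{3.2}$$
Extending $H_1-H_0$ with a cutoff, we may take $H_1$ as close to $H_0$ in $C^{k+1}(\mathbb R^n)$ as we wish. In particular,
$$|DH_1|\le1\ \text{ on }B_\eta,\qquad|H_1|\le c\ \text{ on }[-c,c]^n\quad(c_*\le c\le\beta).\tag{3.3}$$

Theorem 2.1 applies to all these $H_1$, with the same $K$ and $a_0$, and with any of the variables $\pm z_i$ in the role of $x$. If $Q$ is negative definite on $\{p_i=0\}$, we apply it to $-w(-z,t)$ and $-H_1$.

We say that a function $v$ has the *bound $(R,c)$* in a set if
$$v(X)-v(Y)\le R+c\,|X-Y|_1$$
for all $X,Y$ in that set. Here $|\cdot|_1$ is the $\ell^1$ norm.

**Lemma 3.4.** *There are $\vartheta\in(0,1)$, $a_1>0$ and $C$ such that the following holds for large $j$. Let $0<a\le a_1$, $T=a^{-K}$, $c_*\le c\le2c_*-a$ and*
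$$RT^2+\epsilon_jT/R\le1/C.\tag{3.4}$$
*If $u_j$ has the bound $(R,c)$ in $B_s$, with $s\le r_0$, then it has the bound $(\vartheta R,c+a)$ in $B_{s-CRT}$.*

**Proof.** The new bound follows from the old one when $|X-Y|_1\ge R/a$. So fix $X_1\in B_{s-CRT}$ and put
$$v(X)=R^{-1}\big(u_j(X_1+RX)-u_j(X_1)\big)\qquad\text{on }B_{CT}.$$
It suffices to prove $v(X)-v(0)\le\vartheta+(c+a)|X|_1$ for $|X|_1\le T$.

Let $C_1$ be a common Lipschitz constant of the $u_j$ for $|\cdot|_1$. Then $v$ has the concave modulus $\ell\mapsto\min(C_1\ell,1+c\ell)$, and we extend it to $\mathbb R^N$ with the same modulus. Since $c\le\beta/2$, the function $v$ has the bound $(\vartheta_0,\beta)$, where
$$\vartheta_0=\frac{C_1}{C_1+\beta/2}<1.$$
Put $\gamma=(1-\vartheta_0)/8$. Choose a smooth function $\chi$ with $\beta|X|_1\le\chi\le\beta|X|_1+\gamma$, $|\partial_i\chi|\le\beta$ and $|D^2\chi|\le C$. Define
$$v^+(X)=\max_Y[v(Y)-\chi(Y-X)],\qquad v^-(X)=\min_Y[v(Y)+\chi(Y-X)].$$
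The extrema are attained at $|Y-X|_1\le4/\beta$. Both functions have gradients in $[-\beta,\beta]^N$, the function $v^+$ has the bound $(1,c)$, and
$$v\le v^++\gamma,\qquad v^-\le v+\gamma,\qquad v^+\le v^-+\vartheta_0 .\tag{3.5}$$

Suppose that a test function touches $v^+$ from above at $X\in B_{10T}$, and let $Y$ be a maximizer. The gradient of the test function is then $D\chi(Y-X)$, and $v-\chi(\cdot-X)$ has a maximum at $Y$. Use (3.1) at the corresponding point and freeze the coefficients at $X_1$. By (3.2), we get in the viscosity sense
$$v^+_t+H_1(D_zv^+)\le C(RT+\epsilon_j/R)\le\frac\gamma{3T}\qquad\text{in }B_{10T}.$$
The last inequality holds if the constant in (3.4) is large enough. In the same way, $v_t^-+H_1(D_zv^-)\ge-\gamma/(3T)$.

Let $w$ solve $w_t+H_1(D_zw)=0$ for $t>-2T$, with $w=v^+$ at $t=-2T$. Then $|D_zw|\le\eta$. By (3.3), the speed of propagation is at most $1$. Local comparison therefore gives $v^+\le w+\gamma$ and $w\le v^-+\vartheta_0+\gamma$ for $|X|_1\le T$. With (3.5),
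$$v(X)-v(0)\le w(X)-w(0)+\vartheta_0+4\gamma .$$

By Theorem 2.1 in each of the $2n$ coordinate directions, $w(\cdot,t)$ has the bound $(na,c+a)$ for $t\ge-T$. By (3.3), the functions $\pm(c+a)(|z-z'|_1+t)$ are a supersolution and a subsolution, respectively. Comparison with them gives
$$w(X)-w(0)\le na+(c+a)|X|_1 .$$
The lemma follows with $a_1=\min(a_0,\gamma/n)$ and $\vartheta=\vartheta_0+5\gamma$. ∎

**Proof of Theorem 3.2.** *Step 1: scales larger than $\epsilon_j$.* Since $u(X)=o(|X|)$, for small $r$ and all large $j$ the function $u_j$ has the bound $(R_0,c_*)$ in $B_r$, where $0<R_0=o(r)$. Put $R_i=\vartheta^iR_0$. As long as $R_i\ge\epsilon_j$, let
$$a_i=\alpha\max\{R_i/R_0,\ \epsilon_j/R_i\}^{1/(4K)},\qquad T_i=a_i^{-K}.$$
The $a_i$ are dominated by two geometric sequences. We can thus fix $\alpha\le a_1$, independent of $r$ and $j$, such that $\sum a_i\le c_*$. Moreover,
$$R_iT_i^2\le\alpha^{-2K}R_0,\qquad\frac{\epsilon_jT_i}{R_i}\le\alpha^{-K}\Big(\frac{\epsilon_j}{R_i}\Big)^{3/4},\qquad\sum_iR_iT_i\le CR_0=o(r).$$
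For small $r$ and a large constant $A$, condition (3.4) therefore holds whenever $R_i\ge A\epsilon_j$. Iterating Lemma 3.4, we conclude that for large $j$,
$$u_j\ \text{ has the bound }(A\epsilon_j,2c_*)\text{ in }B_{r/2}.\tag{3.6}$$
This includes the case $\epsilon_j=0$, in which the iteration does not stop.

*Step 2: the scale $\epsilon_j$.* We claim that
$$\limsup_{j\to\infty}\ \operatorname*{ess\,sup}_{B_{r/4}}\partial_eu_j\le2c_*\qquad\text{whenever }|e|_1=1.$$
Suppose not. By (3.6), along a subsequence we have $\epsilon_j>0$ and $\partial_eu_j(X_j)\ge c'>2c_*$ for some $X_j\in B_{r/4}$.

Return to the original coordinates. By interior elliptic or parabolic estimates, a subsequence of $\epsilon_j^{-1}\big(u_j(X_j+\epsilon_jX)-u_j(X_j)\big)$ converges in $C^\infty_{\rm loc}$ to a Lipschitz solution of an equation
$$G_1(Dv)=\Delta'v\qquad\text{in }\mathbb R^N.$$
This solution satisfies $m:=\sup\partial_ev>2c_*$ and, by (3.6),
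$$v(X+\lambda e)-v(X)\le A+2c_*\lambda\qquad(\lambda\ge0).\tag{3.7}$$

After replacing $v$ by a limit of its translates, we may assume $\partial_ev(0)=m$. The function $\partial_ev$ solves the linearized equation. By the strong maximum principle, it equals $m$ on $\mathbb R^N$ in the static case, and on $\{t\le0\}$ in the time-dependent case. Both sets contain arbitrarily long segments parallel to $e$, which contradicts (3.7).

This proves the claim. Since $c_*$ was arbitrary, the theorem follows. ∎

## 4. Stationary and time-dependent problems – Consequences and examples

**Theorem 4.1.** *Assume that $F(X,s,\cdot)$ is nondegenerate at each of its zeros, for all $X$ and $s$.*

1. *Let $u^\epsilon$ be locally equi-Lipschitz solutions of (3.1) converging locally uniformly to $u$ as $\epsilon\to0$. Then $Du^\epsilon\to Du$ and $\epsilon\Delta'u^\epsilon\to0$ at every point of differentiability of $u$, and in $L^m_{\rm loc}$ for all $m<\infty$.*
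2. *If $u$ is a locally Lipschitz viscosity solution of $F=0$, then $Du$ is continuous on the set where it exists. In particular, if $u$ is differentiable everywhere, it is $C^1$.*
3. *A family of viscosity solutions of $F=0$ that is bounded in $W^{1,\infty}_{\rm loc}$ is precompact in $W^{1,m}_{\rm loc}$ for all $m<\infty$.*

**Proof.** Apply Theorem 3.2 to $u^{\epsilon_j}$ for the first assertion, to $u_j=u$ for the second, and to a locally uniformly convergent subsequence for the third. Convergence in $L^m_{\rm loc}$ follows from Rademacher's theorem and dominated convergence. ∎

The Lipschitz bounds hold under the usual coercivity and structure conditions (see [13], [18]). Thus the theorem applies to the stationary and Eikonal-like problems of [18] whenever $H$ satisfies the third-order condition of the Introduction.

**Generic Hamiltonians in the plane.** By the Appendix, for $H$ in a residual subset of $C^\infty(\mathbb R^2)$, Theorem 4.1 applies to
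$$u_t+H(D_xu)+V(x,t,u)=\epsilon\Delta_xu$$
for every smooth $V$. It also applies to the corresponding static equations, whose solutions are time-independent solutions of this one.

**The double well.** Let $H(x,p)=W(p)+V(x)$, where $W(p)=(|p|^2-1)^2$ and $V$ is smooth, in any dimension. For both problems displayed in the Introduction, equi-Lipschitz approximations converging to $u$ satisfy $D_xu^\epsilon\to D_xu$ in $L^m_{\rm loc}$ for all $m<\infty$.

Indeed,
$$D^2W[e^2]=4(|p|^2-1)|e|^2+8(p\cdot e)^2,\qquad D^3W[e^3]=24\,(p\cdot e)|e|^2 .$$
So (A) holds when $|p|\ne1$, and Theorem 3.2 gives convergence almost everywhere outside $Z=\{|D_xu|=1\}$. By the equation, $W(D_xu^\epsilon)\rightharpoonup W(D_xu)$ weakly-$*$ in $L^\infty_{\rm loc}$. Since $W\ge0$, it follows that $|D_xu^\epsilon|\to1$ locally in measure on $Z$. Together with weak convergence, this gives strong convergence on $Z$ as well.

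**Large time behavior.** Panov proved decay of almost periodic solutions in one dimension [14] and for convex $H$ [15]. Theorem 3.2 gives decay of the gradient without convexity or almost periodicity.

**Corollary 4.2.** *Let $u$ be a Lipschitz viscosity solution of $u_t+H(D_xu)=0$ in $\mathbb R^n\times[0,\infty)$, with $u(x,0)-P\cdot x$ bounded. If $p_{n+1}+H(p)$ is nondegenerate at $(P,-H(P))$, then*
$$\|D_xu(\cdot,t)-P\|_{L^\infty}\to0\qquad\text{as }t\to\infty.$$

**Proof.** By comparison, $u-P\cdot x+tH(P)$ is bounded. For any $x_j$ and any $t_j\to\infty$, the solutions $t_j^{-1}\big(u(x_j+t_jx,t_jt)-P\cdot x_j\big)$ converge uniformly to $P\cdot x-tH(P)$. Apply Theorem 3.2 at $(0,1)$. ∎

**Two counterexamples.** Some nondegeneracy is necessary in Theorem 3.2. If $G$ vanishes on a segment $[P-e,P+e]$, then the functions $P\cdot X+j^{-1}\sin(j\,e\cdot X)$ solve $G(Du)=0$, and their gradients converge only weakly.

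In one space dimension, segments are the only obstruction to compactness. This is false in the plane, even if every line has finite contact with the graph of $H$.

**Theorem 4.3.** *There is a coercive polynomial $H$ on $\mathbb R^2$, affine on no segment, such that $H(Du)=0$ has a nonconstant periodic Lipschitz viscosity solution.*

**Proof.** Let $\mathcal T$ be a closed triangle in $(0,1)^2$, with sides $S_1,S_2,S_3$. Choose unit vectors $b_i$ and points $z_i\notin\mathcal T$ with $S_i\subset z_i+\mathbb R_+b_i$. Put
$$H(p)=\prod_{i=1}^3\big(|p-b_i|^2-1\big)^2,\qquad v_i(x)=(x-z_i)\cdot b_i-|x-z_i| .$$
The polynomial $H$ is coercive and has degree $12$ on every line. Each $v_i$ is nonpositive. It is smooth near $\mathcal T$ and satisfies $H(Dv_i)=0$ there. In $\mathcal T$, it vanishes exactly on $S_i$.

Let $u=\max_iv_i$ on $\mathcal T$ and $u=0$ on the rest of the square, and extend periodically. Then $u$ is Lipschitz and nonconstant. It is a supersolution because $H\ge0$.

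At each point, $u$ is touched from below by a smooth solution: by an active $v_i$ in the interior of $\mathcal T$, by $v_i$ on $S_i$, and by $0$ outside $\mathcal T$. A test function touching $u$ from above at that point has the same gradient as this solution. Hence $u$ is also a subsolution. ∎

The functions $j^{-1}u(jx)$ solve $u_t+H(D_xu)=0$ and converge uniformly to $0$, but no subsequence of their gradients converges strongly. Thus neither Tartar's compactness criterion nor Panov's decay criterion extends to all nonconvex Hamiltonians in two space dimensions.

## 5. Appendix

We prove the genericity statement used in Section 4.

**Theorem 5.1.** *For $H$ in a residual subset of $C^\infty(\mathbb R^2)$, the function $p_3+H(p)$ satisfies (B) at all its zeros.*

**Proof.** Consider the following three conditions on the $5$-jet of $H$ at a point:

1. $D^2H=0$.
2. $D^jH[e^j]=0$ for $j=2,3,4,5$ and some unit vector $e$.
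3. $D^2H$ has rank one, and $D^3H[e^3]=0$ for $e$ in its kernel.

The first defines a submanifold of codimension $3$. The second imposes four independent linear equations for each $e$ in a circle, so it defines a semialgebraic set of codimension at least $3$. The third defines a submanifold of codimension $2$.

By Thom's transversality theorem [11], for a residual set of $H$ the first two conditions hold nowhere, and the third holds on a set without accumulation points. For such $H$, the second fundamental form of the graph never vanishes, and the order is at most $5$ in every direction.

Now take a point where $\det D^2H=0$ and the third condition fails. The only null direction of $D^2H$ is its kernel, and $D^3H$ does not vanish in that direction. The order at this point is therefore at most $3$ in every direction. This is (B). ∎
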